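# Logarithmic corrections for spread-out Bernoulli percolation in six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that sufficiently spread-out, finite-range Bernoulli percolation on $\mathbb Z^6$ has mean-field exponents with the logarithmic corrections predicted by the renormalisation group. The susceptibility is of order $(\beta_c-\beta)^{-1}|\log(\beta_c-\beta)|^{2/7}$, the critical two-point function is of order $|x|^{-4}(\log|x|)^{1/21}$, and the critical volume tail is of order $n^{-1/2}(\log n)^{2/7}$. In particular, the triangle condition fails.

## 1. Introduction

Let $J$ be the uniform probability measure on $\{x\in\mathbb Z^6:1\le\|x\|_\infty\le L\}$. Open each edge $xy$ independently with probability $p(x-y)=1-e^{-\beta J(x-y)}$. This is the model studied by Duminil-Copin and Panis [DP] in dimensions $d>6$. Let $K$ be the cluster of $0$, let $\beta_c$ be the critical point, and write $|\cdot|$ for the Euclidean norm. Set
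$$\tau(x)=\mathbb P(x\in K),\qquad \chi=\mathbb E|K|,\qquad \xi^2=\frac1{12\chi}\sum_x|x|^2(J*\tau)(x),\qquad \nabla=\tau*\tau*\tau(0).$$

**Theorem 1.** There is $L_0$ such that the following hold for every $L\ge L_0$, with constants depending on $L$. As $\varepsilon=\beta_c-\beta\downarrow0$,
$$\chi\asymp\frac{|\log\varepsilon|^{2/7}}{\varepsilon},\qquad \xi\asymp\frac{|\log\varepsilon|^{5/42}}{\varepsilon^{1/2}},\qquad \mathbb E|K|^2\asymp\frac{|\log\varepsilon|^{2/7}}{\varepsilon^{3}},\qquad \nabla\asymp|\log\varepsilon|^{8/7}.$$
For $|x|\ge2$ and $n\ge2$,
$$\tau_{\beta_c}(x)\asymp\frac{(\log|x|)^{1/21}}{|x|^4},\qquad \mathbb P_{\beta_c}(|K|\ge n)\asymp\frac{(\log n)^{2/7}}{\sqrt n}.$$
Moreover, $c\varepsilon\le\mathbb P_{\beta_c+\varepsilon}(|K|=\infty)\le C\varepsilon|\log\varepsilon|^{2/7}$ for small $\varepsilon>0$.

The proof also identifies the crossover from mean-field behaviour.

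**Theorem 2.** Let $c_*=189/(32\pi^3)$ and $\lambda=1+c_*L^{-6}\log\chi$. As $L\to\infty$, uniformly in $0\le\beta<\beta_c$,
$$(\beta_c-\beta)\chi\sim\lambda^{2/7},\qquad \chi/\xi^2\sim6L^{-2}\lambda^{1/21}.$$
Also, uniformly in $|x|\ge\exp((\log L)^2)$,
$$\tau_{\beta_c}(x)\sim\frac{3\,(1+2c_*L^{-6}\log|x|)^{1/21}}{2\pi^3L^2|x|^4}.$$

We do not treat the nearest-neighbour model. We also do not prove the predicted matching lower bound on $\mathbb P_{\beta_c+\varepsilon}(|K|=\infty)$.

**Previous results.** The logarithmic exponents come from the non-rigorous renormalisation group analysis of Essam, Gaunt and Guttmann [EGG]. See [H3] for the resulting conjectures.

- Mean-field behaviour is known for spread-out models with $d>6$ [HS, HHS] and for the nearest-neighbour model with $d\ge11$ [FH]. The recent approaches of [DP, DMPS, BR] also require $d>6$.
- Hutchcroft [H1] proved mean-field behaviour up to logarithms, *assuming* that $\nabla$ diverges at most polylogarithmically.
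- Hutchcroft [H2, H3] computed the corrections for hierarchical percolation and for long-range percolation with $d=3\alpha<6$. These models belong to a different universality class: the volume correction is $(\log n)^{1/4}$ and the two-point function has none.
- Chen and Sakai [CS] treated an infinite-variance model on $\mathbb Z^6$, for which the triangle condition holds.
- Gao [Ga] found the one-arm correction for the six-dimensional metric-graph loop soup, whose two-point function is explicit.

To my knowledge, even $\chi=\varepsilon^{-1+o(1)}$ was not known for any finite-range Bernoulli percolation on $\mathbb Z^6$.

**The method.** We follow
$$u=\chi^{-2}\,d\chi/d\beta,\qquad V=\chi^{-3}\,\mathbb E|K|^2,\qquad Z=\chi/\xi^2$$
as functions of $t=\log\chi$. We show that $V\sim u^2$ and that, up to summable errors,
$$\frac{d\log u}{dt}=-\gamma,\qquad\frac{d\log Z}{dt}=\frac\gamma6,\qquad\text{where }\gamma=\frac{V^2Z^3}{128\pi^3}.$$

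The obstacle is that the BK inequality replaces $u$ and $V$ by $1$. Its error terms are then powers of $Z^3$, which diverges. We therefore use plain BK bounds only for errors that gain a power of a ratio of scales. For the other errors, a mixing theorem (Section 4) recovers the missing factors of $u$. It rests on an exact recursion whose kernel is the three-point function. A martingale covariance formula then gives the one-loop correction (Section 8).

Several ideas are borrowed. Bootstrapping together with a regularity estimate follows [DP]. Comparison of different parameters by sprinkling is central to [DMPS, BR]. A relation between branching and blocking vertices appears in [H3]. The relation $V\sim u^2$ expresses concentration of an escape probability, as in Lawler's work on four-dimensional random walks [La].

## 2. Set-up

Until Section 10, $\beta<\beta_c$. We freely use the BK inequality, Russo's formula, the tree-graph inequality, the exponential tail of $|K|$, and the fact that $\chi\uparrow\infty$ as $\beta\uparrow\beta_c$ [AN, Gr]. Write $\langle x\rangle=\max(1,|x|)$ and $\partial_af=f(\cdot+a)-f$.

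Let $\tau_A(x_1,\dots,x_k)$ be the probability that the $x_i$ are connected without using any vertex of $A$. We call $A$ an *obstacle*, and omit it when it is empty. Put
$$h(v,A)=\chi^{-1}\sum_x\tau_A(v,x)\in[0,1].$$
For $B\subset A$, BK gives
$$\tau_B(v,x)-\tau_A(v,x)\le\sum_{a\in A\setminus B}\tau_B(v,a)\tau_B(a,x),\tag{2.1}$$
$$(\tau_B-\tau_A)(x_1,x_2,x_3)\le\sum_{a\in A\setminus B}\sum_{i=1}^3\tau_B(x_i,a)\,\tau_B\big(a,(x_j)_{j\ne i}\big).\tag{2.2}$$

Given $\beta_0\le\beta$, we realise the configuration as the union of independent *old* edges, with parameter $\beta_0$, and *new* edges, with parameter $\Delta=\beta-\beta_0$. We write $\tau_0,\chi_0,\dots$ for quantities at $\beta_0$, and $A_x$ for the old cluster of $x$. If a line in a BK bound must use a new edge, it can be replaced by $\Delta\,\tau*J*\tau$. We call this *doubling* the line.

### 2.1 Two exploration identities

Suppose we have revealed a connected set $\mathcal C\ni v$, looking only at edges that touch it. Examine in turn the unrevealed edges $e=(y,z)$ with $y\in\mathcal C$ and $z\notin\mathcal C$. Let $p_e$ be the probability that $e$ is open, and let $\mathcal C_e$ be the set found before $e$ is examined. If $e$ is open, add the cluster of $z$ off $\mathcal C_e$. The configuration off $\mathcal C_e$ is always fresh.

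Work off $B$, and take for $\mathcal C$ the cluster of $v\notin A\cup B$ off $A\cup B$. The edges $e$ then lead into $A$, and
$$\tau_B(v,\cdot)-\tau_{A\cup B}(v,\cdot)=\mathbb E\sum_ep_e\,\tau_{\mathcal C_e\cup B}(z,\cdot).\tag{2.3}$$
If instead $\mathcal C=A_0$, the edges $e$ are new, and
$$\tau-\tau_0=\mathbb E\sum_ep_e\,\tau_{\mathcal C_e}(z,\cdot).\tag{2.4}$$

For the second identity, explore $K$ by querying one edge $e=(y,z)$ at a time, with $y$ discovered and $z$ undiscovered. Let $Q_e$ be the event that $e$ is queried in this direction, and let $\mathcal F_e$ be the history before the query. Let $K^e$ be the cluster of $0$ with $e$ deleted. Then
$$\{y\in K^e,\ z\notin K^e\}\subset Q_e\subset\{y\in K^e\}.$$
For a set function $F$, put $D_zF(S)=\mathbb EF(S\cup S')-F(S)$, where $S'$ is an independent cluster of $z$ off $S$ (empty if $z\in S$). Orthogonality of martingale increments gives
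$$\operatorname{Cov}(X(K),F(K))=\sum_ep_e(1-p_e)\,\mathbb E\Big[1_{Q_e}\,\mathbb E\big(D_zX(K^e)\mid\mathcal F_e\big)\,\mathbb E\big(D_zF(K^e)\mid\mathcal F_e\big)\Big].\tag{2.5}$$
This also holds off a fixed set, or conditionally on an initial part of the exploration. In upper bounds we restore the deleted edge using $(1-p_e)\mathbb Ef(\text{configuration without }e)\le\mathbb Ef$ for $f\ge0$.

### 2.2 The bootstrap

Let $\mathbb E^*f=\mathbb E[|K|f]/\chi$. For $m=1,2$, put
$$u^{(m)}(\beta_0,\beta)=\sum_vJ(v)\,\mathbb E^*h(v,A_0)^m,\qquad u^{(m)}=u^{(m)}(\beta,\beta).$$
Russo's formula reads
$$\frac{d\tau}{d\beta}(x)=\sum_{y,z}J(z-y)\,\mathbb E\big[1_{y\in K}\,\tau_K(z,x)\big].\tag{2.6}$$
Hence $u=u^{(1)}$. Using a dot for $d/dt$, the probability measures $\rho=\tau/\chi$ and $\nu=\dot\tau/\chi$ satisfy
$$\dot\rho=\nu-\rho,\qquad\nu\le u^{-1}\rho*J*\rho,\qquad\dot\beta=(u\chi)^{-1}.\tag{2.7}$$

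Apply (2.5) with $X=F=|\cdot|$, so that $D_zX(S)=\chi h(z,S)$. The Cauchy–Schwarz and Jensen inequalities give, respectively,
$$\|p\|_1u^2\le V-\chi^{-1}\le\|p\|_1u^{(2)}.\tag{2.8}$$
The first bound is a form of the Durrett–Nguyen inequality [DN].

With $\lambda=1+c_*L^{-6}t$, define
$$\Lambda=L^6\lambda,\qquad\bar u=\lambda^{-2/7},\qquad\bar Z=6L^{-2}\lambda^{1/21}.$$
Then
$$\bar u^4\bar Z^3=216\,\Lambda^{-1},\qquad\bar u^2\bar Z^3\le216\,\Lambda^{-3/7},\qquad\bar u\bar Z^3\le216\,\Lambda^{-1/7}.\tag{2.9}$$
We write $\Lambda[r],\bar u[r],\bar Z[r]$ for the values at $t=2\log r$. Changing $t$ by $O(\log\Lambda)$ changes these quantities by a factor $1+o(1)$.

Finally, define a modulus of continuity and a kernel by
$$\omega(a)=\|\partial_a\rho\|_1,\qquad T(x,y)=\sum_wp(x-w)\,\tau(0,w,x+y).$$
The hypotheses, with an absolute constant $M\ge1$ chosen in Section 6, are:

- **(H1)** $u/\bar u$ and $Z/\bar Z$ lie in $[1/2,2]$.
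- **(H2)** $u^{(2)}(\beta_0,\beta)\le4\bar u_0^2$ for all $\beta_0\le\beta$.
- **(H3)** $\|\nu\|_2\le2M\xi^{-3}$.
- **(H4)** $\|T\|_{\ell^q\to\ell^q}\le1/2$ for $q=48/31$ and $q=2$.
- **(H5)** $\omega(a)\le2\Lambda(|a|/\xi)^{1/2}$ for all $a$.

**Proposition 2.1.** Let $L$ be large, and suppose (H1)–(H5) hold on $[0,\bar\beta]$, where $\bar\beta<\beta_c$. Then, on this interval, $u/\bar u=1+o(1)$ and $Z/\bar Z=1+o(1)$, and (H2)–(H5) hold with their right sides halved.

The hypotheses hold at $\beta=0$, and the quantities involved are continuous on $[0,\beta_c)$. So the proposition implies that its conclusions hold on all of $[0,\beta_c)$. Sections 3–9 prove it, and all parameters there lie in $[0,\bar\beta]$.

**Conventions.** Constants, including those in $\lesssim$, do not depend on $L,\beta,\bar\beta$. The symbol $o(1)$ refers to $L\to\infty$, uniformly in $\beta$ and $\bar\beta$. A factor $\Lambda^{o(1)}$ is $\lesssim\Lambda^\delta$ for each fixed $\delta>0$. We write
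$$f\preceq g\quad\text{if}\quad f\le\Lambda^Cg.$$
Statements involving auxiliary exponents hold for $L$ large in terms of those exponents. Only finitely many values are used in the end.

## 3. Crude bounds

**Lemma 3.1.** Let $\beta_0\le\beta$.

(a) $\beta\lesssim1$, $\ \Delta\lesssim(\bar u_0\chi_0)^{-1}$, and $\|\tau-\tau_0\|_{3/2}\lesssim(t-t_0)\bar Z$.

(b) $\tau(x)\le\exp\big(1-|x|/(\chi^{1/2}\Lambda^{10})\big)$.

(c) $\|\tau*J*\tau-\tau_0*J*\tau_0\|_\infty\le\Lambda_0^C/\chi_0$, and $\tau(x)\le\Lambda[\langle x\rangle]^C\langle x\rangle^{-4}$.

*Proof.* (a) Integrate (2.7) and the bound $\|\chi\nu\|_{3/2}\le\chi\|\nu\|_2^{2/3}\lesssim\bar Z$.

(b) We use induction on $\lceil t\rceil$. Choose $\beta_0$ with $\chi_0=\max(1,\chi\Lambda^{-10})$. Put $D=\chi^{1/2}\Lambda^7$ and $j=\lceil\Lambda^2\rceil$. By induction, outside an event of probability $e^{-\Lambda^2/4}$, no old path starting within distance $10jD$ of $0$ travels distance $D/2$.

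Outside this event, a self-avoiding open path from $0$ to a point at distance at least $3jD$ contains successive endpoints $z_1,\dots,z_j$ of new edges with $D\le|z_i-z_{i-1}|\le3D$, where $z_0=0$. By BK and Chebyshev's inequality, this has probability at most $(12\Delta\chi\xi^2/D^2)^j$. Since $\Delta\chi\lesssim\Lambda^{10+2/7}$ and $\xi^2\lesssim\chi\Lambda^{1/3}$, that is at most $e^{-j}$.

As $\chi\le e^{6\Lambda}$, the ball $S$ of radius $4jD$ satisfies $\sum_{y\in S,z\notin S}\tau(y)p(z-y)\le1/e$. Now iterate the Simon–Lieb inequality $\tau(x)\le\sum_{y\in S,z\notin S}\tau(y)p(z-y)\tau(x-z)$, valid for $x\notin S$.

(c) By (a) and Young's inequality, $\|\tau*\tau*\tau\|_\infty\preceq1$. So the $t$-derivative of $\tau*J*\tau$ is $\preceq1/\chi$, which gives the first bound. For the second, choose $\chi_0^{1/2}=\langle x\rangle\Lambda[\langle x\rangle]^{-13}$. If $\chi_0<1$ the claim is trivial, and if $\chi_0>\chi$ it follows from (b). Otherwise use $\tau\le\tau_0+\Delta\,\tau*J*\tau$, the first bound, and (b) at $\beta_0$. ∎

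Let $G_s(x)=\langle x\rangle^{-s}\exp(-|x|/(\chi^{1/2}\Lambda^C))$, where $C$ may increase from line to line. Then $\tau\preceq G_4$. For $0\le a,b<6$,
$$G_a*G_b\preceq G_{a+b-6}\ \text{ if }a+b>6,\qquad G_a*G_b\preceq\chi^{(6-a-b)/2}G_0\ \text{ otherwise}.\tag{3.1}$$
*Crude bounds* are those obtained from the tree-graph inequality and these estimates. They are unaffected by steps of length $O(L)$.

By (b), each summed point may be restricted to $\preceq\chi^3\le e^{18\Lambda}$ sites. We may therefore ignore events of probability $e^{-c\Lambda^2}$. In particular, we treat all old clusters in the relevant region as having diameter at most $\chi_0^{1/2}\Lambda^{12}$.

Put
$$\sigma=\tfrac18,\qquad\theta(x)=(\langle x\rangle^2/\chi)^{\sigma/2},\qquad N(v,A)=\sum_{a\in A}\theta(a-v)\langle a-v\rangle^{-4}.$$

**Lemma 3.2.** We have
$$\sum_x\sum_{|a|\le r}G_4(a)\,\mathbb P(x\in K,\ a\in K\setminus A_0)\preceq\chi r^2/\chi_0\qquad(r\ge1),\tag{3.2}$$
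$$\sup_a\mathbb E\big[1_{y\in K}N(a,K)\big]\preceq\theta(y)G_4(y),\tag{3.3}$$
$$\mathbb E^*N(0,A_0)+\chi_0^{-1}\sum_y\mathbb E\big[1_{y\in A_0}N(y,K)\big]\preceq(\chi_0/\chi)^{\sigma/2}.\tag{3.4}$$

*Proof.* In (3.2), a line of the tree between $0$ and $a$ is doubled. So the sum of the probability over $x$ is at most $2\chi\Delta\|\tau*\tau*\tau\|_\infty\preceq\chi/\chi_0$.

The expectation in (3.3) is $\preceq\chi^{-\sigma/2}\sum_wG_4(w)G_4(w-y)\langle w-a\rangle^{\sigma-2}$. For $|w-a|\ge|y|$, use (3.1). For the other terms, use $G_4(w)G_4(w-y)\preceq G_4(y)(G_4(w)+G_4(w-y))$.

Both terms of (3.4) are $\preceq\chi^{-\sigma/2}\sum_w\tau_0(w)\langle w\rangle^{\sigma-2}$, by the tree-graph inequality. ∎

## 4. Mixing

Fix a finite set $B$. With the exploration of (2.3), put $\mathcal Kd(v,A)=\mathbb E\sum_ep_e\,d(z,\mathcal C_e)$.

**Lemma 4.1.** Let $d\ge0$ be bounded and vanish when $v\in A\cup B$. Suppose that, for all other $v$ and finite $A$,
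$$d(v,A)\le\mathcal Kd(v,A)+\sum_{a\in A}g(v,a-v),\qquad g\ge0.$$
Then $d(v,A)\le\sum_{a\in A}W(v,a-v)$. Here $W=(1-T)^{-1}g$ if $g$ does not depend on $v$, and in general $\sum_vW(v,\cdot)=(1-T)^{-1}\sum_vg(v,\cdot)$. Moreover,
$$(1-T)^{-1}(\theta G_4)\preceq\theta G_4.$$

*Proof.* The set $\mathcal C_e$ lies in the cluster of $v$. So $\mathcal K$ transforms a bound $\sum_{a\in A}g(v,a-v)$ into one of the same form, with $g(v,x)$ replaced by $\sum_yT(x,y)g(v+x,y)$. Iterate. The remainder after $n$ steps is at most $\|d\|_\infty\sum_{a\in A}T^{n-1}(p*\tau)(a-v)$, which tends to $0$ by (H4).

Let $q=48/31=6/(4-\sigma)$. By (H4), $W=(1-T)^{-1}(\theta G_4)$ has $\|W\|_q\preceq\chi^{-\sigma/2}$. By Young's inequality, $G_4*W$ satisfies the same bound in $\ell^{6/(2-\sigma)}$. Hölder's inequality gives
$$TW(x)\preceq\chi^{-\sigma/2}\,\|G_4(x+\cdot)G_4\|_{6/(4+\sigma)}\preceq\theta(x)G_4(x).$$
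Finally, $W=\theta G_4+TW$. ∎

**Lemma 4.2.** With $W=(1-T)^{-1}\big((p*\tau)\,\omega\big)$,
$$\|\tau_A(v,\cdot)-h(v,A)\tau(v,\cdot)\|_1\le\chi\sum_{a\in A}W(a-v)\preceq\chi N(v,A),\tag{4.1}$$
$$\|\partial_b\tau_A(v,\cdot)\|_1\preceq\chi\,\theta(b)^3\big(1+N(v,A)\big).\tag{4.2}$$

*Proof.* Let $R(v,A)=\tau_A(v,\cdot)-h(v,A)\tau(v,\cdot)$, and take $B=\emptyset$. Summing (2.3) gives $1-h=\mathcal Kh$. Hence
$$R(v,A)=-\mathcal KR(v,A)+\mathbb E\sum_ep_e\,h(z,\mathcal C_e)\big(\tau(v,\cdot)-\tau(z,\cdot)\big).$$
Apply Lemma 4.1 to $\|R\|_1$, noting that $\omega\preceq\min(1,\theta^4)$ by (H5). Then apply it to $\|\partial_bR\|_1$, using
$$\|\partial_b\partial_x\rho\|_1\le2\min(\omega(b),\omega(x))\preceq\theta(b)^3\theta(x).\qquad∎$$

In the next two lemmas, $k\in\{2,3\}$ is the number of points. The point $y$ is absent when $k=2$.

**Lemma 4.3.** Let $A,B$ lie in the ball of radius $\chi^{1/2}$ about $0$. Put $N_A=N(0,A)$ and $N_B=N(0,B)$. Then
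$$\sum_{v,y}|\tau_B(0,v+b,y)-\tau_B(0,v,y)|\preceq\chi^{2k-3}\theta(b)^3(1+N_B),\tag{4.3}$$
$$\sum_{v,y}|\tau_{B\cup(v+A)}(0,v,y)-h(0,A)h(0,B)\tau(0,v,y)|\preceq\chi^{2k-3}(N_A+N_B+N_AN_B).\tag{4.4}$$

*Proof.* We may assume $0\notin B$. For $k=2$, (4.3) is (4.2). For $k=3$, write
$$\tau_B(0,v,y)=\mathbb E\big[\tau_B(0,v)-\tau_{B\cup S}(0,v)\big],$$
where $S$ is the cluster of $y$ off $B$. If $0\in S$, the bracket equals $\tau_B(0,v)$. Otherwise, expand it by (2.3). Apply (4.2) and (3.3), and use $\sum_y\mathbb P(a\in S)\le\chi$. The left side of (4.3) is then
$$\preceq\chi^2\theta(b)^3\sum_aG_4(a)\big(1+\theta(a)+N(a,B)\big)\preceq\chi^3\theta(b)^3(1+N_B).$$

Put $h_v=h(v,B)$. Expanding $1-h_v=\chi^{-1}\sum_x(\tau-\tau_B)(x,v)$ from $x$ in the same way gives $\sum_v|h_{v+b}-h_v|\preceq|B|\chi\theta(b)^3$. Now $0\le h\le1$, $\|G_4\|_{3/2}\preceq1$ and $|B|\le\chi^2N_B$. So Hölder's inequality yields
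$$\sum_v|h_{v+b}-h_v|\,G_4(v+b)\preceq\theta(b)(|B|\chi)^{1/3}\le\chi\theta(b)(1+N_B).\tag{4.5}$$

For any finite $S$, write $U(v,S)=\tau_{S\cup B}(0,v,y)$ and $U(v)=U(v,\emptyset)$. Crudely, $\sum_yU(v)\preceq\chi^{2k-4}G_4(v)$. For $k=2$, (2.3) gives
$$h_vU(v,S)-h(v,S\cup B)U(v)=-\mathbb E\sum_ep_e\big[h_vU(z,\mathcal C_e)-h(z,\mathcal C_e\cup B)U(v)\big].$$
For $k=3$, the bracket contains two further terms, bounded by $1_{0\in\mathcal C_e}\tau(z,y)$ and $1_{y\in\mathcal C_e}\tau(z,0)$.

Let $d(v,S)$ be the absolute value of the left side, summed over $y$. Lemma 4.1 applies with
$$g(v,x)=(p*\tau)(x)\sum_y\big(|U(v+x)-U(v)|+|h_{v+x}-h_v|\,U(v+x)\big)+g'(v,x).$$
Here $g'$ accounts for the two further terms, and crudely $\sum_vg'(v,x)\preceq\chi^2G_2(x)$. By (4.3) and (4.5), $\sum_vg(v,\cdot)\preceq\chi^{2k-3}(1+N_B)\theta G_4$. Hence
$$\sum_vd(v,v+A)\preceq\chi^{2k-3}N_A(1+N_B).$$

Next replace $h_v$ by $1$, and $h(v,(v+A)\cup B)$ by $h(0,A)$. By (2.1), this costs $\preceq\chi^{2k-4}\sum_{b\in B}G_2(b)\le\chi^{2k-3}N_B$. We have now replaced the obstacle $v+A$ by the factor $h(0,A)$. Use this result once more, with the two points exchanged and an empty second obstacle, to remove $B$. ∎

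**Lemma 4.4.** For set functions $F,F'$ with values in $[0,1]$,
$$\sum_{x,y}\Big|\mathbb E\big[F(A_0)F'(A_x-x)1_{x,y\in K}\big]-\mathbb E^*F(A_0)\,\mathbb E^*F'(A_0)\,\tau(0,x,y)\Big|\preceq\chi^{2k-3}(\chi_0/\chi)^{\sigma/2}.$$

*Proof.* The four differences obtained from $F$ or $1-F$ and $F'$ or $1-F'$ sum to zero. So it suffices to bound the positive part. Choose $\beta_1$ with $\chi_1=(\chi_0\chi)^{1/2}$. We may assume $\chi_1\Lambda^{26}\le\chi$, since otherwise the claim is trivial. We may also discard the terms with $|x|\le\chi_1^{1/2}\Lambda^{13}$.

For $k=3$, discard the event that $x,y\in K$ but $x$ and $y$ are not connected off $A_0$. On this event, either one of them lies in $A_0$, or they are reached disjointly through two new edges leaving $A_0$. Its total mass is therefore at most $2\chi_0^2\chi+\Delta^2\chi_0^3\chi^2\preceq\chi_0\chi^2$. Do the same at $A_x$. On the remaining event,

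$(*)$ some cluster off $A_0\cup A_x$ contains $y$ and is joined to both $A_0$ and $A_x$ by open new edges.

Run the exploration of (2.4) from $A_0$, but add only $\beta_1$-clusters. Call the resulting sets $\mathcal C'_e\subset\mathcal C_e$. Do the same from $A_x$. The two explorations stay in disjoint balls, so we may treat them as independent.

Let $e,e'$ be the first open edges leading to the cluster in $(*)$. That cluster avoids $\mathcal C'_e\cup\mathcal C'_{e'}$. Take a union bound over $e,e'$, and apply (4.4), (4.3) and (3.4). Up to the allowed error, the expectation in the lemma is at most $I(F)I(F')\tau(0,x,y)$, where
$$I(F)=\mathbb E\Big[F(A_0)\sum_ep_e\,h(z,\mathcal C'_e)\Big].$$

With $\mathcal C_e$ in place of $\mathcal C'_e$, this expression equals $\mathbb E[F(A_0)|K\setminus A_0|]/\chi\le\mathbb E^*F(A_0)$. A point of $\mathcal C_e\setminus\mathcal C'_e$ is reached through an earlier new edge, by a path that is not $\beta_1$-open. So by (2.1), the two expressions differ by at most
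$$\Delta^2\,\mathbb E|A_0|^2\,(\beta-\beta_1)\,\|\tau*\tau*\tau\|_\infty\preceq\chi_0/\chi_1.\qquad∎$$

**Lemma 4.5.** For $\beta_0\le\beta_1\le\beta$,
$$|u^{(2)}(\beta_0,\beta)-u^{(2)}(\beta_0,\beta_1)|\le\Lambda_1^C(\chi_0/\chi_1)^{\sigma/4}.$$

*Proof.* By summing over unit steps, we may assume $t\le t_1+1$. Put $\eta=(\chi_0/\chi)^{\sigma/4}$ and $r^2=\eta\chi$. Chebyshev's inequality at a smaller parameter gives $\sum_{|x|\le r}\tau_1(x)\succeq r^2$. Doubling the line gives $\sum_{|x|\le r}(\tau-\tau_1)(x)\preceq\eta r^2$, also in the presence of an obstacle.

Sum the approximations in Lemma 4.4 (with $k=2$ and $F'=1$) and in (4.1) over a ball of radius $r$, at both parameters. It follows that $\mathbb E^*F(A_0)$ changes by $\preceq\eta$, and that $h(v,A)$ changes by $\preceq\eta+N(v,A)/\eta$. Conclude with (3.4). ∎

## 5. Vertex factors

Call $\beta$ *early* if $t\le2(\log L)^2$, and *late* if $t\ge(\log L)^2$. In this section $\beta$ is late, so $\chi$ exceeds every fixed power of $\Lambda$.

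The *length at depth $n$* is $\chi^{1/2}\Lambda^{-n}$. The *parameter at depth $n$* is the $\beta_0$ for which $\chi_0^{1/2}$ equals this length. Its old clusters are called *local clusters*.

The *natural size* of a diagram counts $\chi^3$ for each summed point and $\chi^{-2}$ for each line. An error is *negligible* if, for every $j$, suitable depths make it at most $\Lambda^{-j}$ times the natural size. Depths are chosen in order of appearance, each large in terms of $j$ and the earlier depths. They do not depend on $L$ or $\beta$. Unless we say otherwise, errors in functions are measured in $\ell^1$ with one point fixed. Thus a $k$-point function has natural size $\chi^{2k-3}$.

Let $\tau^>=\tau-\tau_{\beta'}$, where the depth of $\beta'$ is chosen last. Put $\mathcal E=\tau^>\cdot(\tau^>*\tau^>)$. Then $\tau-\tau^>$ is negligible, and $\|\tau^>\|_{3/2}\lesssim\bar Z\log\Lambda$. The inequalities of Young and Hölder give
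$$\|\mathcal E\|_1\le\|(\tau^>)^{*3}\|_\infty\le\bar Z^3\Lambda^{o(1)},\qquad\sum_x\prod_{l=1}^3(\tau^>)^{*i_l}(x)\le\bar Z^6\Lambda^{o(1)}\tag{5.1}$$
for $(i_1,i_2,i_3)=(1,2,3)$ or $(2,2,2)$. We call the last sum a *theta diagram* of that type.

Points are *separated* if their mutual distances exceed the length at a fixed depth $n$.

**Lemma 5.1.** Consider a sum over separated points of a product of connection probabilities linking them. Each of the following operations causes a negligible error.

(i) Changing a factor by a negligible function. This includes replacing $\tau$ by $\tau^>$, and moving an argument to a neighbour.

(ii) Removing obstacles. Suppose an expectation contains the indicator that two or three of the points, including $x_1,x_2$, are connected. Let $z_i$ be a neighbour of $x_i$, and let $A_{x_i}$ be local clusters of sufficiently large depth. Then a factor $\tau_{A_{x_1}\cup A_{x_2}}(z_1,z_2,\dots)$ inside the expectation may be replaced by $h(z_1,A_{x_1})h(z_2,A_{x_2})\tau(x_1,x_2,\dots)$. The same holds with one obstacle.

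(iii) In such an expectation, replacing one or two factors $\sum_{z_i}J(z_i-x_i)h(z_i,A_{x_i})^m$ by $u^{(m)}(\beta_0,\beta)$, which is $\lesssim\bar u^m$.

*Proof.* Each $k$-point factor is at most $\Lambda^{C(n)}\chi^{-k}$, and each point ranges over $\preceq\chi^3$ sites. This gives (i), with (4.3) for the shift of an argument. Lemma 4.4 and (H2) then give (iii).

For (ii), restrict to the event $(*)$, as in Lemma 4.4. A union bound over its two new edges shows that the local clusters have shapes $S_1,S_2$, and $(*)$ holds, with probability at most
$$\Lambda^{C(n)}\chi^{-k}\pi(S_1)\pi(S_2),\qquad\pi(S)=|S|\,\mathbb P(A_0=S)/\chi_0.$$
This bound does not depend on the positions of the points. So we can fix the shapes and sum the error over positions using (4.4). By (3.4), the $\pi$-mean of $N(0,S)$ is $\preceq(\chi_0/\chi)^{\sigma/2}$. ∎

Call $\psi$ *admissible* if $\psi=\rho*\psi'$ for some $\psi':\mathbb Z^6\to[0,1]$. For such $\psi$, put
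$$\varphi=\rho*\psi,\qquad\|\varphi\|=\sup\varphi,\qquad\Theta_S(z,v)=\chi^{-1}\sum_x\tau_S(z,v,x)\psi(x).$$

**Proposition 5.2.** The following hold up to negligible errors, with $\beta_0$ at sufficiently large depth.

(a) $\tau(0,x,y)\lesssim\bar u^2\sum_w\tau^>(w)\tau^>(x-w)\tau^>(y-w)$.

(b) $0\le u^{(m)}(\beta_0,\beta)-u^{(m)}\le\bar u^{m+2}\bar Z^3\Lambda^{o(1)}$.

(c) $0\le u^{(1)}(\beta_0,\beta)\,\tau*\tau-d\tau/d\beta\lesssim\bar u^3\,\tau*\mathcal E*\tau$. This also holds pointwise at points separated from $0$.

(d) For admissible $\psi$, with $\mathcal E'=\mathcal E+\|\mathcal E\|_11_{\{0\}}$,
$$\Theta(y,0)=V\sum_f\tau(y-f)\tau(f)\varphi(f)+O\big(\bar u^4\|\varphi\|\,\mathcal E'*\tau^>*\tau^>(y)\big).$$

*Proof.* (a) Apply (2.5) to $1_{x\in K}$ and $1_{x'\in K}$. The increments are $\tau_{K^e}(z,x)$ and $\tau_{K^e}(z,x')$, and the product of the means is negligible. Replacing $K^e$ by $A_y^e$, the local cluster of $y$ with $e$ deleted, increases the increments. By (4.1) and (3.4), the resulting expression is, up to a negligible error,
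$$\sum_z\mu(z)\tau(x-z)\tau(x'-z),\qquad\mu(z)=\sum_{e=(y,z)}p_e(1-p_e)\,\mathbb E\big[1_{Q_e}\mathbb E(h(z,A_y^e)\mid\mathcal F_e)^2\big].\tag{5.2}$$
Jensen's inequality, Lemma 4.4 and (H2) give $\mu\lesssim\bar u^2\tau$ up to a negligible error. This proves (a).

(b) and (c). Consider
$$E_m(y,a)=\sum_zJ(z-y)\,\mathbb E\big[1_{y\in K,\,a\in K\setminus A_y}\,h(z,A_y)^{m-1}\tau_{A_y}(z,a)\big].$$
By (3.2), rooted at $y$, we may assume that $a$ is separated from $y$. Crude bounds then let us assume that both are separated from $0$. Drop the condition $a\notin A_y$, and replace $A_y$ by a deeper local cluster. Both steps increase the expression. Lemma 5.1 and (a) give, up to a negligible error,
$$E_m(y,a)\lesssim\bar u^{m+2}\sum_w\tau(w)\,\tau^>(w-y)\tau^>(y-a)\tau^>(a-w).\tag{5.3}$$
By (2.1), the difference in (b) is at most $m\|E_m\|_1/\chi$. This proves (b).

Replacing $K$ by $A_y$ in the obstacle in (2.6) increases that expression by at most $\sum_{y,a}E_1(y,a)\tau(x-a)$. By (4.1) and Lemma 4.4, the new expression is $u^{(1)}(\beta_0,\beta)\,\tau*\tau$ up to a negligible error. This proves (c) in $\ell^1$.

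For fixed $x$ separated from $0$, crude bounds let us discard $y$ close to $0$ or $x$ in the main term. Since $\sum_yE_1(y,a)\preceq G_4(a)$, we may also discard $a$ close to $x$ in the error term. Lemma 5.1 then gives the pointwise statement.

(d) We bound what was lost in (a). Decomposing a path at its first visit to $K$ gives
$$\tau_{A_y}(z,x)-\tau_K(z,x)\le\sum_{a\in K\setminus A_y}\Big(1_{a=z}+\sum_{a'}\tau_K(z,a')p(a-a')\Big)\tau(x-a).$$
Bound the other increment by $\tau(x'-z)$. Separate $0,y,a$ as above, and use $\tau_K\le\tau_{A_y\cup A_a}$ with deeper local clusters. Each obstacle gives a factor $\bar u$, so the resulting kernel in $(y,a)$ obeys (5.3) with $m=2$. Hence $\tau(0,x,x')$ differs from (5.2) by a negligible term plus
$$O(\bar u^4)\sum_{w,y,a}\tau(w)\,\tau(x'-y)\,\tau(x-a)\,\tau^>(w-y)\tau^>(y-a)\tau^>(a-w).\tag{5.4}$$

Summing over both points gives $\|\mu\|_1/\chi=V+O(\bar u^4\|\mathcal E\|_1)$. Next sum the three-point function over one point, in two ways: with that point as the root in (5.2), and with another point as the root. Since the three-point function is symmetric,
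$$\mu*\tau=V\,\tau*\tau+O(\bar u^4\,\mathcal E'*\tau*\tau)$$
up to a negligible error. Convolving with $\psi'/\chi^2$ gives $\mu*\psi/\chi=V\varphi+O(\bar u^4\|\mathcal E\|_1\|\varphi\|)$ uniformly, again up to a negligible error. Now apply (5.2) and (5.4) to $\tau(x,y,0)$, rooted at $x$, and sum against $\psi(x)/\chi$. ∎

## 6. The two-point function

Suppose $\beta$ is early. Write $\tau=1_{\{0\}}+(\tau-1_{\{0\}})$, and use Lemma 3.1(a), $J(0)=0$, $\|J\|_{3/2}\lesssim L^{-2}$ and $\|J\|_3\lesssim L^{-4}$. Together with (2.1), this gives
$$0\le1-u\le J*\tau*\tau*\tau(0)\lesssim L^{-6}(1+t)^3.\tag{6.1}$$
Combine (6.1) and (2.7) for early $\beta$ with Proposition 5.2(b,c) for late $\beta$. For every $\beta$ and each fixed $j$, we obtain
$$\nu\le(1+\Lambda^{-1/4})\,\rho*J*\rho+\nu^*,\qquad0\le\nu^*\le\nu,\quad\|\nu^*\|_1\le\Lambda^{-j}.\tag{6.2}$$
In particular, $\|\nu-\rho*J*\rho\|_1\lesssim\Lambda^{-1/4}$.

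**Moments.** Write $[f]_i=\sum_x|x|^if(x)$. We claim that
$$[\rho]_{2i}+[\nu]_{2i}\le C_i\,\xi^{2i}\qquad(i\ge1).\tag{6.3}$$
By Lemma 3.1(b), $\nu^*$ contributes at most $\xi^{2i}$ when $j$ is large. The case $i=1$ follows from the definition of $\xi$. For $i\ge2$, induction and (6.2) give $\frac d{dt}[\rho]_{2i}\le\frac32[\rho]_{2i}+C\xi^{2i}$. Since $\xi^2\asymp e^t/\bar Z$, integration gives (6.3).

Thus the mass of $\rho$ and $\nu$ beyond distance $\xi\Lambda^\delta$ is smaller than any fixed power of $1/\Lambda$. Also,
$$12\xi^2=[\rho]_2+[J]_2,\qquad\tfrac d{dt}(12\xi^2)=[\nu]_2-[\rho]_2.\tag{6.4}$$
By Cauchy–Schwarz, $[\nu]_2=[\rho*J*\rho]_2+O(\Lambda^{-1/8}\xi^2)$. Hence
$$\big|\tfrac d{dt}\log Z\big|\lesssim\Lambda^{-1/8}.\tag{6.5}$$

**Fourier transform.** For $k\in[-\pi,\pi]^6$, put $w=12\xi^2(1-\hat J)/[J]_2$ and $\ell=(w+\hat J)^{-1}$. Then $w\asymp\xi^2\min(|k|^2,L^{-2})$. The function $\ell$ is the characteristic function of a $J$-walk with a geometric number of steps, and it has the same second moment as $\rho$.

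**Lemma 6.1.** $\|\hat\rho-\ell\|_\infty\lesssim\Lambda^{-1/32}$.

*Proof.* Fix $k\ne0$. By (6.2) and (6.5), $d=\hat\rho-\ell$ satisfies $d(0)=0$ and
$$\dot d=\big(\hat J(\hat\rho+\ell)-1\big)d+O(\Lambda^{-1/8}).$$
Let $t_k$ be the first time at which $w\ge20$, and let $\eta=\Lambda(t_k)^{-1/32}$. While $w\le\eta$, Taylor's formula and (6.3) give $|d|\lesssim\eta^2$.

The remaining time until $t_k$ is at most $\log(1/\eta)+O(1)$, and the coefficient of $d$ is at most $1$. So $|d|\lesssim\eta$ up to time $t_k$. Afterwards $\ell\le1/19$, and the coefficient is at most $-1/2$ as long as $|d|\le1/4$. Hence $|d|\lesssim\eta e^{-(t-t_k)/2}+\Lambda^{-1/8}$. ∎

**Improvement of (H3).** We have $\rho=\chi^{-1}1_{\{0\}}+\int_0^te^{s-t}\nu_s\,ds$. Since $\|\nu\|_{13/9}\le\|\nu\|_2^{8/13}$, the integral has $\ell^{13/9}$ norm $\lesssim\xi^{-24/13}$. By Hausdorff–Young,
$$\int\hat J^2|\hat\rho|^{13/4}\lesssim\xi^{-6}.\tag{6.6}$$
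For late $\beta$, this also holds without the factor $\hat J^2$.

Split according to whether $|\hat\rho|\le2\ell$. This gives
$$\int\hat J^2\hat\rho^4\le16\int\hat J^2\ell^4+o(\xi^{-6})\le C_1\xi^{-6},$$
where $C_1$ does not depend on $M$. For the last inequality, treat $|k|\le1/L$ directly, and use $\|J\|_2^2\lesssim L^{-6}$ for the other $k$. Crudely $\|\nu\|_3\preceq\chi^{-2}$, so interpolation gives $\|\nu^*\|_2=o(\xi^{-3})$. By (6.2), $\|\nu\|_2\le M\xi^{-3}$ for a suitable absolute constant $M$.

**Lemma 6.2.** For some $c>0$,
$$\omega(a)\lesssim\Lambda^{o(1)}\big((|a|+L)/\xi\big)^{3/4}+\Lambda^{-c}.\tag{6.7}$$
For late $\beta$,
$$\dot\nabla=\frac{Z^3}{128\pi^3}\big(1+O(\Lambda^{-c})\big),\qquad\sum_x|x|^2\tau(x)\,\tau*\tau(x)=\frac{Z^3\xi^2}{64\pi^3}\big(1+O(\Lambda^{-c})\big).\tag{6.8}$$

*Proof.* By Lemma 6.1, $|e^{ik\cdot a}-1|^2|\hat\rho|^{3/4}\lesssim((|a|+L)/\xi)^{3/2}+\Lambda^{-c}$. With (6.6), this bounds $\|\partial_a(\rho*J*\rho)\|_2$. Apply Cauchy–Schwarz inside the ball of radius $\xi\Lambda^\delta$, and (6.3) outside it. By (6.2), $\|\partial_a\nu\|_1$ then satisfies the bound in (6.7). Integrating in $t$ gives (6.7), since $\chi^{-1}\lesssim L^2/\xi^2$.

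For late $\beta$, we may replace $\ell$ in Lemma 6.1 by $\ell_\xi=(1+\xi^2|k|^2)^{-1}$. By (6.6),
$$\|\hat\rho^2-\ell_\xi^2\|_2\lesssim\Lambda^{-c}\xi^{-3}.\tag{6.9}$$
The quantities in (6.8) are $3\chi^3\langle\nu,\rho*\rho\rangle$ and $\chi^3\langle|x|^2\rho,\rho*\rho\rangle$. By (H3), (6.3) and the crude $\ell^3$ bound, $\||x|^2\nu\|_2\le\Lambda^{o(1)}\xi^{-1}$. By integration, the same holds for $\rho$.

We may therefore replace $\hat\rho^2$ by $\ell_\xi^2$, smoothly cut off at $\xi|k|=\Lambda^{c'}$ with $c'$ small. Apply Parseval's identity, moving the derivatives in the second expression onto the smooth factor. Then replace $\hat\nu$ and $\hat\rho$ by their uniform approximations $\ell_\xi^2$ and $\ell_\xi$. The result follows from
$$\int_{\mathbb R^6}\frac{dk}{(2\pi)^6(1+|k|^2)^4}=\frac1{384\pi^3},\qquad\int_{\mathbb R^6}\frac{8|k|^2\,dk}{(2\pi)^6(1+|k|^2)^5}=\frac1{64\pi^3}.\qquad∎$$

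## 7. Improvement of (H4) and (H5)

Let $\mathcal W_n(r)=\{x:r\Lambda[r]^{-n}\le\langle x\rangle\le r\Lambda[r]^n\}$. By Lemma 3.1(c),
$$T(x,y)\le\sum_w\tau(x+w)(p*\tau)(w)\tau(y-w)\le\Lambda[d_+]^C\,d_+^{-4}d_-^{-2},\tag{7.1}$$
where $d_+$ and $d_-$ are the largest and smallest of $\langle x\rangle,\langle y\rangle,\langle x+y\rangle$.

**Lemma 7.1.** Fix $n$. For all $r\ge1$ and $q\in[3/2,2]$, the restriction of $T$ to $\mathcal W_n(r)^2$ has $\ell^q$ operator norm at most $\bar u[r]\Lambda[r]^{-1/8}$.

*Proof.* If $\chi^{1/2}\le r\Lambda[r]^{-n-12}$, use Lemma 3.1(b). If $\chi^{1/2}>r\Lambda[r]^{n'}$, lower $\beta$ until equality holds. By doubling a line, this changes the restricted kernel by at most $\Lambda[r]^{C(n)-2n'}r^{-4}\langle x+y\rangle^{-2}$, which is harmless for large $n'$. So we may assume that $r$ and $\chi^{1/2}$ agree up to a fixed power of $\Lambda$.

By Young and Hölder, a kernel $\sum_wf_1(x+w)f_2(w)f_3(y-w)$ has $\ell^q$ operator norm at most $\prod_i\|f_i\|_{3/2}$. For early $\beta$, this bounds the norm of $T$ by $CL^{-2}(1+t)$, which suffices.

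For late $\beta$, use Proposition 5.2(a). The main term has norm at most $\bar u^2\bar Z^3\Lambda^{o(1)}\le\bar u\Lambda^{-1/7+o(1)}$. The remainder is negligible in $\ell^1$ and obeys (7.1). Interpolation with the resulting $\ell^{5/2}$ bound shows that its Hilbert–Schmidt norm on $\mathcal W_n(r)^2$ is negligible. Its $\ell^1$ operator norm there is at most $\Lambda^{C(n)}$. Conclude by Riesz–Thorin. ∎

**Improvement of (H4).** Decompose $T$ into blocks between the shells $\{2^i\le\langle x\rangle<2^{i+1}\}$. For the two values of $q$ in (H4), (7.1) bounds the norm of block $(i,j)$ by $\Lambda[2^{i\vee j}]^C2^{-|i-j|/8}$. For $|i-j|\le n\log\Lambda[2^i]$, use Lemma 7.1 instead. When $n$ is large, all row and column sums of the matrix of block norms are $o(1)$. By Schur's test, $\|T\|_{\ell^q\to\ell^q}=o(1)$.

**Improvement of (H5).** We derive a Hölder estimate from an approximate mean-value property. Let
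$$\Omega=\sup_a\,\omega(a)\big(\xi/(|a|+L)\big)^{1/2}<\infty.$$
Fix $a$. Put $r=|a|+L$ and $R=r\Lambda[r]^\kappa$, where $\kappa>0$ is a small constant. If $R\ge\xi$, then $\omega(a)(\xi/r)^{1/2}\lesssim\Lambda^{\kappa/2}$.

Otherwise choose $\beta_1<\beta$ with $\xi_1=R$. Apply (2.4) with old parameter $\beta_1$ and $\Delta=\beta-\beta_1$. Put
$$\mu_1(z)=\mathbb E\sum_{e=(y,z)}p_e\,h(z,\mathcal C_e),\qquad\Phi(w)=\Delta\sum_{y,z}J(z-y)\,\mathbb P(0\leftrightarrow y\text{ at }\beta_1,\ z+w\in K).$$
The mass of $\mu_1$ is $1-\chi_1/\chi$. By (4.1),
$$\|\rho-\mu_1*\rho\|_1\le\chi_1/\chi+\langle\Phi,W\rangle.\tag{7.2}$$

*Step 1: the kernel $\Phi$.* By the tree-graph inequality,
$$\Phi(w)\le\Delta\chi_1\,J*\tau_1*\tau(w)\le\Lambda[R\vee\langle w\rangle]^C\min\big(\langle w\rangle^{-2},R^2\langle w\rangle^{-4}\big).\tag{7.3}$$
For $q\in[3/2,2]$ with conjugate exponent $q'$, we claim that
$$\|\Phi1_{\mathcal W_n(R)}\|_{q'}\le\Lambda_1^{-1/8+o(1)}\,\bar Z_1^{-1}R^{4-6/q}.\tag{7.4}$$
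Here $\beta\gtrsim1$, so the contribution of $z$ to $\Phi(w)$ is $\lesssim\Delta T(z,w)$. For $R\Lambda_1^{-n'}\le\langle z\rangle\le R\Lambda_1^\delta$, use Lemma 7.1 and $\Delta\lesssim(\bar u_1\bar Z_1R^2)^{-1}$.

The other $z$ contribute at most $\Lambda_1^{C(n)}\sum_z\tau_1*J*\tau_1(z)$ to the $\ell^1$ norm on $\mathcal W_n(R)$, with the sum restricted to those $z$. By (6.3) and crude bounds, this is at most $\Lambda_1^{-j}R^4$ for any fixed $j$, once $n'$ is large. Interpolation with (7.3) proves (7.4). For $q=48/31$ and $q=2$, (7.3) also lets us remove the indicator in (7.4).

*Step 2: the error in (7.2).* On the shell $|x|+L\asymp s$, the function $p*\tau$ has $\ell^q$ norm at most
$$\Lambda[s]^{o(1)}\,\bar Z[s]\,s^{6/q-4}\qquad(q\le2).\tag{7.5}$$
The same holds for $\tau$ when $s\ge L\Lambda[s]$. By Hölder's inequality it suffices to treat $q=2$. Integrate $\|\dot\tau\|_2\lesssim\bar Z/\xi$ over the times with $\xi\ge s\Lambda[s]^{-\delta}$. Earlier times are controlled on the shell by (6.3) and Lemma 3.1(c). The initial term satisfies $\|J\|_2\lesssim L^{-3}$.

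Split $(p*\tau)\omega$ into its parts on $|x|\le R$ and $|x|>R$. Use $q=48/31$ for the first part and $q=2$ for the second. By (7.5), each has $\ell^q$ norm at most $\Lambda_1^{o(1)}\bar Z_1R^{6/q-4}\,\Omega(R/\xi)^{1/2}$. By (H4) and (7.4),
$$\langle\Phi,W\rangle\le\Lambda_1^{-1/8+o(1)}\,\Omega\,(R/\xi)^{1/2}.\tag{7.6}$$

*Step 3: regularity of $\mu_1$.* Suppose $\beta_1$ is late. Let $A_y$ be the local cluster for a parameter $\beta_0$ at large depth below $\beta_1$. Compare $\mu_1(z)$ with
$$\sum_y\big(1-e^{-\Delta J(z-y)}\big)\,\mathbb E\big[1_{0\leftrightarrow y\text{ at }\beta_1}\,h(z,A_y)\big].\tag{7.7}$$
By (2.1), the $\ell^1$ difference is at most $\sum_w\Phi(w)\tau(w)$, with the extra condition $z+w\notin A_y$ in $\Phi$.

The terms with $w\in\mathcal W_n(R)$ contribute at most $\Lambda_1^{-1/8+o(1)}$, by (7.4) and (7.5) with $q=3/2$. For large $n$, the larger $w$ are controlled by (7.3). For the smaller $w$, doubling a line as in (3.2) bounds the modified kernel by $\Lambda_1^C/\chi_0$, so they too contribute negligibly. By Lemma 4.4 at $\beta_1$, (7.7) is a nonnegative combination of translates of $\rho_1$, up to a negligible error.

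If $\beta_1$ is not late, take $A_y=\emptyset$ in (7.7). The difference is then $\lesssim J*\tau_1*\tau*\tau(0)\le\Lambda_1^{-1+o(1)}$. This follows from (6.1) at time $\min(t,2(\log L)^2)$ and the first bound of Lemma 3.1(c).

In both cases, (6.7) gives
$$\|\partial_a\mu_1\|_1\le\Lambda_1^{o(1)}\big(\Lambda_1^{-3\kappa/4}+\Lambda_1^{-c}\big),$$
with $c\le1/8$ independent of $\kappa$.

*Step 4: conclusion.* Since $\partial_a\mu_1$ has sum zero, $\|\partial_a\mu_1*\rho\|_1\le\sum_z|\partial_a\mu_1(z)|\,\omega(z)$. As $\mu_1\le\Delta J*\tau_1$, (6.3) lets us restrict this sum to $|z|\le R\Lambda_1^\delta$. Combining these bounds with (7.2), (7.6) and $\chi_1/\chi\lesssim(R/\xi)^2$ gives
$$\omega(a)(\xi/r)^{1/2}\le C\Lambda^{\kappa/2}+\Omega\,\Lambda_1^{\kappa/2+o(1)}\big(\Lambda_1^{-3\kappa/4}+\Lambda_1^{-c}\big).$$
Take $\kappa=c$. Then $\Omega\le C\Lambda^{c/2}+\Omega/2$, which implies $\omega(a)\le\Lambda(|a|/\xi)^{1/2}$.

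## 8. The one-loop formula

Let $\beta$ be late. Let $\psi,\tilde\psi$ be admissible, with associated functions $\varphi,\tilde\varphi$. For a neighbour $v$ of $0$, put
$$X(S)=\chi^{-1}\sum_{x\in S}\tilde\psi(x),\qquad H(S)=\chi^{-1}\sum_x\tau_S(v,x)\psi(x),\qquad\mathcal M_m=\sum_vJ(v)\,\mathbb E\big[X(K)H(K)^m\big].$$

**Proposition 8.1.** For $m=1,2$,
$$\mathcal M_m=u^{(m)}\varphi(0)^{m-1}\Big\{\tilde\varphi(0)\varphi(0)+mV^2\sum_{w,f}\tau(w)\tau(w-f)\tau(f)\big[\tilde\varphi(0)\varphi(0)-\tilde\varphi(w)\varphi(f)\big]\Big\}+\mathrm{Err},$$
where, for every fixed $j$,
$$|\mathrm{Err}|\le\bar u^m\Lambda^{-8/7+o(1)}\|\tilde\varphi\|\,\|\varphi\|^m+\Lambda^{-j}.$$
The double sum has absolute value at most $\bar Z^3\Lambda^{o(1)}\|\tilde\varphi\|\|\varphi\|+\Lambda^{-j}$.

*Proof.* Call an error *acceptable* if it obeys the bound stated for $\mathrm{Err}$. Choose lengths $s,s'$ and a parameter $\beta_0$ at increasing depths, so that $s\gg s'\gg\chi_0^{1/2}$. Define
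$$\zeta(f)=V\tau(f)\varphi(f)1_{|f|>s'},\qquad Y=m\,\varphi(0)^{m-1}h(v,A_0)^m,\qquad F(S)=H(S)^m+Y\zeta(S),$$
where $\zeta(S)=\sum_{f\in S}\zeta(f)$. The second term of $F$ is designed to cancel the effect on $H^m$ of adding a distant cluster. Let $X^1,H^1,F^1$ denote these functionals for $\psi=\tilde\psi=1$. We claim that
$$\sum_vJ(v)\Big(\mathbb E[XF]-\tilde\varphi(0)\varphi(0)^m\,\mathbb E[X^1F^1]\Big)\quad\text{is acceptable.}\tag{8.1}$$

Explore $K$ by first exploring $A_0$. Apply (2.5) to $X$ and $H^m$ over the whole exploration. Apply it to $X$ and $Y\zeta$ conditionally on the first stage. Then $\mathbb E[XF]$ is the sum of products of means, terms from edges $e=(y,z)$ with $|y|\le s$, and terms from edges with $|y|>s$. We treat these in turn, using $|\varphi(a)-\varphi(0)|\preceq\theta(a)$, which follows from (H5), and $V\lesssim\bar u^2$, which follows from (2.8).

*Step 1: the means.* We have $\mathbb EX=\tilde\varphi(0)$. By (4.1), $\mathbb E|H(K)-\varphi(0)H^1(K)|\preceq\chi^{-\sigma/2}$. So the means for $H^m$ cancel in (8.1), up to a negligible error.

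Given the first stage, the mean of $X$ is $\preceq|A_0|/\chi_0$, and that of $\zeta(K)$ is $\preceq|A_0|/(\chi_0s'^2)$. Their product has expectation $\preceq\chi_0/s'^2$, which is negligible.

*Step 2: edges with $|y|\le s$.* We have $|D_zX|\le1$ and, by (2.1), $|D_zF|\preceq G_2(z)$. By (4.1) and (3.3),
$$\mathbb E\big[1_{y\in K}|D_z(X-\tilde\varphi(0)X^1)(K)|\big]\preceq\theta(y)G_4(y).\tag{8.2}$$
We also claim that
$$\mathbb E\big[1_{y\in K}|D_z(F-\varphi(0)^mF^1)(K)|\big]\preceq\theta(y)G_6(y),\tag{8.3}$$
separately for each of the two terms of $F$. For $Y\zeta$, this is immediate from (3.1).

For $H$, let $S'$ be the added cluster. Apply (2.3) with $B=K$ and $A=S'$, followed by (4.1) and (3.3). If $v\in S'$, apply (4.1) directly. The change in $H-\varphi(0)H^1$ is then
$$\preceq\sum_{a\in S'}G_4(a)\big(\theta(a)+N(a,K)\big).$$
For $H^2$, write $H(K)^2-H(K\cup S')^2=d\,(2H(K)-d)$, where $d$ is the decrease of $H$. This adds a term $\preceq\sum_{a\in S'}G_4(a)N(v,K)$. Averaging over $S'$ and using (3.3) proves (8.3).

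By (8.2) and (8.3), these edges contribute $\preceq\sum_{|y|\le s}\theta(y)G_6(y)\preceq(s^2/\chi)^{\sigma/2}$ to (8.1). This is negligible.

*Step 3: edges with $|y|>s$.* We may assume that none of these is queried in the first stage. Bound $|D_zX|$ by $\|\tilde\varphi\|$. Since $\bar u^5\bar Z^6\lesssim\Lambda^{-8/7}$ by (2.9), it suffices to show that, up to a negligible error,
$$\sum_{v,z}\sum_{|y|>s}J(v)J(z-y)\,\mathbb E\big[1_{y\in K}|D_zF(K)|\big]\le\bar u^{m+5}\bar Z^6\Lambda^{o(1)}\|\varphi\|^m.\tag{8.4}$$

Conditioning on the cluster of $z$ gives the exact identity $D_zH(K)=-\Theta_K(z,v)$. Thus
$$D_zF(K)=-mH(K)^{m-1}\Theta_K(z,v)+Y\sum_f\tau_K(z,f)\zeta(f)+1_{m=2}\,\mathcal R,$$
where $\mathcal R$ is the mean square change of $H$.

Put $A=A_0\cup A_y$. Replace $\Theta_K$ by $\Theta_A$, $\tau_K$ by $\tau_{A_y}$, and $H(K)$ by $H(A_0)$, and drop $\mathcal R$. By (2.2) and (2.1), the three replacements cost at most a constant times
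$$\begin{aligned}
R_1&=H(A_0)^{m-1}\sum_{a\in K\setminus A}\Big[\|\varphi\|\tau_A(a,z,v)+\tau_{A_y}(z,a)\Theta_{A_0}(a,v)+\tau_{A_0}(v,a)\Theta_{A_y}(a,z)\Big],\\
R_2&=Y\sum_{a\in K\setminus A_y}\tau_{A_y}(z,a)\,(\tau*\zeta)(a),\\
R_3&=1_{m=2}\,\|\varphi\|\,\Theta_A(z,v)\sum_{a\in K\setminus A_0}\tau_{A_0}(v,a).
\end{aligned}$$
Applying (2.5) to the cluster of $z$ off $K$ gives $\mathcal R\le\Theta(z,v)^2+R_4$, where
$$R_4=\sum_{a,a'}\tau_{A_y}(z,a)\,p(a'-a)\,\Theta_{A_0}(a',v)^2.$$
The term $\Theta(z,v)^2$ contributes $\preceq s^{-2}$ to (8.4), which is negligible.

We first separate $a$ from $0$ and $y$. Let $n$ be the depth of $s$. In $R_1,R_2,R_3$, the summand is at most $\Lambda^{C(n)}\chi^{-1}(G_4(a)+G_4(a-y))$. Near a point whose local cluster is excluded from the sum, (3.2) applies. The other cases are $a$ near $0$ in $R_2$ and $a$ near $y$ in $R_3$. There the singularity of the summand is only of type $G_2$, so a ball of radius $r$ contributes at most $\Lambda^{C(n)}r^2/\chi$. The same bound holds for $R_4$ near either point.

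Now enlarge each $R_i$ by passing to deeper local clusters, and apply Lemma 5.1, with (4.1) for $H(A_0)$. In every term, the obstacles produce $h(v,A_0)^mh(z,A_y)$, and hence a factor $\bar u^{m+1}$. Every term also gains two factors $\bar u^2$, from Proposition 5.2(a) or from $V$, as follows.

| Term | Sources of $\bar u^2$ | Theta diagram |
|---|---|---|
| $R_1$, first summand | $\tau(0,y,a)$, twice | $(2,2,2)$ |
| $R_1$, other summands | $\tau(0,y,a)$ and $\Theta$ | $(1,2,3)$ |
| $R_2$ | $\tau(0,y,a)$ and $\zeta$ | $(1,2,3)$ |
| $R_3$ | $\tau(0,y,a)$ and $\Theta$ | $(1,2,3)$ |
| $R_4$ | $\Theta$, twice | $(2,2,2)$ |

For example, $R_2$ leads to
$$\bar u^{m+5}\|\varphi\|^m\sum_{w,y,a}\tau^>(w)\,\tau^>(w-y)\,\tau^>(w-a)\,\tau^>(y-a)\,(\tau^>*\tau^>)(a).$$
In this diagram, $w$ and $a$ are joined by paths with one, two and three lines. By (5.1), all the $R_i$ obey (8.4).

It remains to treat the expression left after the replacements. Removing its obstacles by Lemma 5.1(ii) and (4.1) gives
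$$m\,\varphi(0)^{m-1}h(v,A_0)^m\,h(z,A_y)\,\big[\tau*\zeta(y)-\Theta(y,0)\big].$$
By Lemma 5.1(iii), its contribution is
$$\lesssim\bar u^{m+1}\|\varphi\|^{m-1}\sum_{|y|>s}\tau^>(y)\,|\tau*\zeta(y)-\Theta(y,0)|.$$
The cutoff in $\zeta$ has a negligible effect here, since $s'\ll s$. By Proposition 5.2(d) and (5.1), the last sum is at most $\bar u^4\bar Z^6\Lambda^{o(1)}\|\varphi\|$, up to a negligible error. This proves (8.4), and hence (8.1).

*Step 4: evaluating the added term.* Apply Lemma 4.4 to $\mathbb E[h(v,A_0)^m1_{x,f\in K}]$. Then apply Proposition 5.2(d), with $\tilde\psi$, and Proposition 5.2(b). Up to an acceptable error,
$$\sum_vJ(v)\,\mathbb E\big[X(K)\,Y\zeta(K)\big]=m\,u^{(m)}V^2\varphi(0)^{m-1}\sum_w\sum_{|f|>s'}\tau(w)\tau(w-f)\tau(f)\,\tilde\varphi(w)\varphi(f).$$
Insert this identity, and its version for $\psi=\tilde\psi=1$, into (8.1). We obtain the stated formula with the restriction $|f|>s'$. With that restriction, the bound on the double sum follows from (5.1). The terms with $|f|\le s'$ are negligible, because the square bracket is $\preceq\theta(w)+\theta(f)$, so they contribute $\preceq(s'^2/\chi)^{\sigma/2}$. ∎

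## 9. The flow

Recall that $\gamma=V^2Z^3/(128\pi^3)$. By (2.8) and (2.9), $\gamma\asymp1/\Lambda$ for late $\beta$.

**Proposition 9.1.** For late $t$ and $t'\in[t,t+1]$,
$$\frac d{dt}\log Z=\frac\gamma6+O(\Lambda^{-1-c}),\qquad\log\frac{u^{(m)}(t')}{u^{(m)}(t)}=-m\int_t^{t'}\gamma+O(\Lambda^{-1-c}).$$

*Proof of the first formula.* For $m=1$, the identity in Proposition 8.1 is bilinear in $(\tilde\psi',\psi')$. So it extends to bounded signed functions. Apply it to polynomials of degree at most two, truncated at distance $\xi\Lambda^\delta$. By (6.3) and crude bounds, the truncation can then be removed on both sides at negligible cost.

Choose the combination of products of polynomials that equals $|x-y|^2$. By (2.6), the left side becomes $u([\nu]_2+2[\rho]_2)$. On the right, $\tilde\varphi(w)\varphi(f)$ becomes $|w-f|^2+4[\rho]_2$. Hence
$$[\nu]_2=2[\rho]_2-V^2\sum_x|x|^2\tau(x)\,\tau*\tau(x)+O\big(\xi^2\Lambda^{-8/7+o(1)}\big).$$
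Now use (6.4) and (6.8), noting that $[J]_2/\xi^2$ is negligible.

*Proof of the second formula.* We compare the two parameters through observables at a smaller scale. Let $r$ be a length at large depth, and let $B_r$ be the ball of that radius. Put
$$\psi'=\tilde\psi'=1_{B_r}*1_{B_r}/|B_r|,\qquad\Psi=\tau*\psi',\qquad U=\tau*\Psi=\chi^2\varphi.$$
The function $U$ is positive definite, so $\|\varphi\|=\varphi(0)$.

Chebyshev's inequality at a smaller parameter gives $\sum_{B_{r/3}}\tau\gtrsim\bar Zr^2$. So $\Psi\gtrsim\bar Zr^2$ and $U\gtrsim\bar Z^2r^4$ on $B_{r/3}$. Young's inequality with $\tau^>$ gives $U(0)\le\bar Z^2r^4\Lambda^{o(1)}$. Crudely,
$$\Psi(x)\preceq r^6(r+|x|)^{-4},\qquad U(x)\preceq r^6(r+|x|)^{-2}.$$
Define
$$\begin{aligned}
I_1&=\mathcal M_m/\varphi(0)^{m+1},&I_2&=U(0)^{-2}\sum_{w,f}\tau(w)\tau(w-f)\tau(f)U(w)U(f),\\
I_3&=U(0)^{-2}\sum_{x,y}\Psi(x)\psi'(y)\tau(0,x,y),&I_4&=U(0)^{-2}\sum_f\tau(f)\Psi(f)U(f).
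\end{aligned}$$

Keep $r$ fixed and pass from $t$ to $t'$. Every resulting change doubles a line, and the increment of $\beta$ is $\preceq1/\chi$. The following estimates show that each $I_i$ changes by $\preceq r^2/\chi$.

- The quantities $U(x)$, $\sum_x\tau_S(v,x)\Psi(x)$ for fixed $S$, and $\sum_{x\in K}\Psi(x)$ in $L^1(\mathbb P)$ change by $\preceq r^6/\chi$. This is $\preceq r^2/\chi$ relative to $U(0)$.
- Changing the obstacle $K$ in $I_1$ costs $\preceq\chi^{-1}U(0)^{-1}\sum G_4U\preceq r^2/\chi$.
- Doubling a line of the triangle in $I_2$ costs the same amount.
- The sums in $I_3$ and $I_4$ change by $\preceq\chi^{-1}\sum(G_2\Psi U+G_4U^2+r^6G_4\Psi)\preceq r^{10}/\chi$.

So all four changes are negligible.

Proposition 5.2(d) gives $I_3=VI_4+O(\bar u^4\bar Z^3\Lambda^{o(1)})$. The bounds above give $I_4\ge\Lambda^{-o(1)}$. Since $V\asymp\bar u^2$, it follows that $V(t')=V(t)(1+O(\Lambda^{-1/4}))$.

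Proposition 8.1 gives
$$I_1=u^{(m)}\big(1+mV^2(\nabla-I_2)\big)+O\big(\bar u^m\Lambda^{-8/7+o(1)}\big),\qquad V^2|\nabla-I_2|\le\Lambda^{-1+o(1)}.$$
Here $u^{(m)}\ge u^m\gtrsim\bar u^m$. Take logarithms at $t$ and $t'$, and subtract. This yields
$$\log\frac{u^{(m)}(t')}{u^{(m)}(t)}=-mV^2\big(\nabla(t')-\nabla(t)\big)+O(\Lambda^{-1-c}).$$
Conclude with (6.8). ∎

**End of the proof of Proposition 2.1.** We have already improved (H3)–(H5). At $\beta=0$, $Z=12/[J]_2\sim6L^{-2}$. By (6.1) and (6.5), for early $\beta$ we have $u\sim1$, $u^{(2)}\sim1$ and $Z\sim6L^{-2}$.

The errors in Proposition 9.1, summed over all unit time intervals, are $O(L^{-6c})=o(1)$. Therefore, uniformly,
$$u^{(2)}\sim u^2,\qquad Z\sim6L^{-2}u^{-1/6}.$$
For late $\beta$, (2.7) gives $\|p\|_1\sim\beta\sim1$. So (2.8) gives $V\sim u^2$, and hence
$$\gamma\sim\frac{216}{128\pi^3L^6}\,u^{7/2}.$$
By Proposition 9.1, the increment of $u^{-7/2}$ from $t$ to $t'\le t+1$ is $c_*L^{-6}(t'-t+o(1))$. Thus $u^{-7/2}\sim\lambda$, which gives $u\sim\bar u$ and $Z\sim\bar Z$.

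It remains to improve (H2). The improved bound is trivial when $\beta_0$ is early. Otherwise, fix a large depth $n$. If $\beta_0$ has depth at most $n$ below $\beta$, monotonicity and Proposition 5.2(b) give $u^{(2)}(\beta_0,\beta)\le(1+o(1))\bar u_0^2$. If not, choose $\beta_1<\beta$ so that $\beta_0$ has depth $n$ below $\beta_1$. Apply the previous case at $\beta_1$, and then Lemma 4.5, whose error is at most $\Lambda_1^{-1}=o(\bar u_0^2)$. ∎

## 10. Proofs of the theorems

All the preceding estimates now hold on $[0,\beta_c)$.

**Subcritical quantities.** By (2.7),
$$\beta_c-\beta=\int_t^\infty\frac{e^{-s}}{u(s)}\,ds\sim\frac{\lambda^{2/7}}{\chi}.$$
Together with $Z\sim\bar Z$, this proves the first two claims of Theorem 2.

For fixed $L$, it follows that $t\asymp|\log\varepsilon|$. We have $Z\asymp t^{1/21}$ and $V\asymp t^{-4/7}$, and (6.8) gives $\dot\nabla\asymp t^{1/7}$. Since $\xi^2=\chi/Z$ and $\mathbb E|K|^2=V\chi^3$, the four subcritical estimates of Theorem 1 follow.

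**The critical two-point function.** Let $r=|x|\ge\exp((\log L)^2)$. By left-continuity in $\beta$,
$$\tau_{\beta_c}(x)=\int_0^\infty\chi\,\nu(x)\,dt.$$
Lemma 3.1(b) and the bound $\chi\nu(x)\preceq\chi^{-1}r^{-2}$ let us restrict to times at which $\xi/r$ lies between two fixed powers of $\Lambda[r]$. These times are late, and $Z\sim\bar Z[r]$ throughout. By (6.3) and crude bounds, $\tau*\tau(x)$ and $\nu(x)$ are negligible when $\xi\le r\Lambda^{-\delta}$.

By (6.2), Lemma 5.1(i) and (5.1),
$$\tfrac d{dt}\,\tau*\tau(x)=2\chi\,\nu*\tau(x)\le\chi^{-1}\bar Z^3\Lambda^{o(1)}.$$
Integrate this from the time when $\xi=r\Lambda^{-\delta}$. Then integrate the pointwise upper bound on $d\tau/d\beta$ in Proposition 5.2(c). Since $\delta$ is arbitrary, we obtain
$$\tau*\tau(x)\le\bar Z^2|x|^{-2}\Lambda^{o(1)},\qquad\tau(x)\le\bar Z|x|^{-4}\Lambda^{o(1)}.\tag{10.1}$$
These bounds hold for every point whose norm is within a fixed power of $\Lambda$ of $r$. Smaller distances contribute negligibly to the sums below.

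Now fix a small $\delta>0$. By (10.1), the times with $\xi\ge r\Lambda^\delta$ contribute $o(\bar Zr^{-4})$. So suppose $\Lambda^{-\delta}\le\xi/r\le\Lambda^\delta$. Proposition 5.2(b,c), (10.1) and (2.9) give
$$\nu(x)=\rho*\rho(x)+O\big(\xi^{-6}\Lambda^{-3/7+C\delta}\big).$$
Let $|a|\le\xi\Lambda^{-c'}$, and split the convolution $\sum_w\rho(w)\,\partial_a\rho(x-w)$ at $|w|=\xi\Lambda^{-c''}$. By (10.1),
$$|\partial_a(\rho*\rho)(x)|\le\xi^{-6}\Lambda^{C\delta}\big(\Lambda^{-2c''}+\Lambda^{4c''}\omega(a)\big).$$
Choose $\delta\ll c''\ll c'\ll c$, and use (6.7). Then $\rho*\rho(x)$ is close to its average at scale $\xi\Lambda^{-c'}$, which we evaluate by (6.9). For some $c_1>0$ independent of $\delta$, this gives
$$\nu(x)=\xi^{-6}\big(\mathcal G(x/\xi)+O(\Lambda^{-c_1+C\delta})\big),$$
where $\mathcal G$ has Fourier transform $(1+|k|^2)^{-2}$ on $\mathbb R^6$.

By (6.5), $dt\sim d\log\xi^2$. Moreover,
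$$\int_0^\infty\xi^2(1+\xi^2|k|^2)^{-2}\,d\log\xi^2=|k|^{-2},$$
which is the Fourier transform of $(4\pi^3|x|^4)^{-1}$. Therefore
$$\tau_{\beta_c}(x)\sim\frac{\bar Z[r]}{4\pi^3r^4}.$$
This completes the proof of Theorem 2, and gives the two-point estimate of Theorem 1.

**Cluster volumes.** We use the entropy comparison of [DM, H1]. Constants may now depend on $L$. Let $\beta<\beta_c\le\beta'$ be close to $\beta_c$, and explore $K$ until $n$ vertices are found or the cluster is exhausted. The relative entropy of the law of this exploration at $\beta$, with respect to its law at $\beta'$, is at most $C(\beta'-\beta)^2\chi(\beta)$. Relative entropy dominates the squared Hellinger distance. So
$$\mathbb P_{\beta'}(|K|\ge n)\le2\,\mathbb P_\beta(|K|\ge n)+C(\beta'-\beta)^2\chi(\beta)\le C\chi(\beta)\big(n^{-1}+(\beta'-\beta)^2\big).$$
Take $\beta=\beta_c-n^{-1/2}$, and take $\beta'=\beta_c$ or $\beta'=\beta_c+n^{-1/2}$. This gives the upper bounds on the critical tail and on the percolation probability. The lower bound $c\varepsilon$ on the latter is the standard mean-field bound [Gr].

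For the lower bound on the tail, take $\beta=\beta_c-\delta n^{-1/2}$, with $\delta$ a small constant. By the upper bound just proved,
$$\mathbb E_\beta\big[|K|;\,|K|<n\big]\le Cn^{1/2}(\log n)^{2/7}\le\chi(\beta)/2.$$
By monotonicity and Cauchy–Schwarz,
$$\mathbb P_{\beta_c}(|K|\ge n)\ge\frac{\chi(\beta)^2}{4\,\mathbb E_\beta|K|^2}\ge c\,\frac{(\log n)^{2/7}}{\sqrt n}.$$
This completes the proof of Theorem 1. ∎

## References

[AN] M. Aizenman and C. M. Newman, Tree graph inequalities and critical behavior in percolation models, *J. Stat. Phys.* 36 (1984).

[BR] A. Blanc-Renaudie, Markovian renormalisation for percolation in high-dimension: Semi-decidability of mean field behavior, arXiv:2609.20764.

[CS] L.-C. Chen and A. Sakai, Critical two-point function for long-range models with power-law couplings: The marginal case for $d\ge d_c$, *Comm. Math. Phys.* 372 (2019).

[DM] V. Dewan and S. Muirhead, Upper bounds on the one-arm exponent for dependent percolation models, *Probab. Theory Related Fields* 185 (2023).

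[DMPS] H. Duminil-Copin, A. Markar, R. Panis and G. Slade, A random walk approach to high-dimensional critical phenomena, arXiv:2605.21438.

[DN] R. Durrett and B. Nguyen, Thermodynamic inequalities for percolation, *Comm. Math. Phys.* 99 (1985).

[DP] H. Duminil-Copin and R. Panis, An alternative approach for the mean-field behaviour of spread-out Bernoulli percolation in dimensions $d>6$, *Probab. Theory Related Fields* (2025), arXiv:2410.03647.

[EGG] J. W. Essam, D. S. Gaunt and A. J. Guttmann, Percolation theory at the critical dimension, *J. Phys. A* 11 (1978).

[FH] R. Fitzner and R. van der Hofstad, Mean-field behavior for nearest-neighbor percolation in $d>10$, *Electron. J. Probab.* 22 (2017).

[Ga] Y. Gao, Critical one-arm probabilities for metric-graph loop soups in dimensions $d\ge3$, arXiv:2611.06298.

[Gr] G. Grimmett, *Percolation*, 2nd ed., Springer, 1999.

[H1] T. Hutchcroft, On the derivation of mean-field percolation critical exponents from the triangle condition, arXiv:2106.06400.

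[H2] T. Hutchcroft, Critical cluster volumes in hierarchical percolation, arXiv:2211.05686.

[H3] T. Hutchcroft, Critical long-range percolation III: The upper critical dimension, arXiv:2508.18809.

[HHS] T. Hara, R. van der Hofstad and G. Slade, Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models, *Ann. Probab.* 31 (2003).

[HS] T. Hara and G. Slade, Mean-field critical behaviour for percolation in high dimensions, *Comm. Math. Phys.* 128 (1990).

[La] G. F. Lawler, *Intersections of Random Walks*, Birkhäuser, 1991.
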